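\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\newtheorem{thr}{Theorem}[section]
\newtheorem{df}[thr]{Definition}
\newtheorem{lm}[thr]{Lemma}
\newtheorem{pr}[thr]{Proposition}
\newtheorem{co}[thr]{Corollary}
\begin{document}
\title{The symplectic cone of a mapping torus and SW theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent {\bf Abstract.} We determine which closed oriented $4$-manifolds fibering over the circle are symplectic, and which of their real cohomology classes contain a symplectic form. This answers a question of Li and Ni, and extends to arbitrary monodromy the results of Vidussi and of Friedl--Vidussi on $S^1\times N$. We also show that the conjecture of Li and Liu on the symplectic cone, which Vidussi disproved on $S^1\times N$, becomes true for all symplectic mapping tori once Taubes' constraints are imposed on the finite covers. As an application we find symplectic mapping tori that have no circle action and are not surface bundles over the torus.

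\section{Introduction}

Let $N$ be a closed irreducible $3$-manifold with $b_1(N)>1$. Vidussi proved in \cite{V} that if $S^1\times N$ is symplectic, then some face of the Thurston unit ball of $N$ lies in a face of the Alexander unit ball. This was evidence for Taubes' conjecture that $N$ fibers over the circle. The conjecture was proved in \cite{FV1}, and sharpened in \cite{FV2,FV3} to the following

\begin{thr}[Friedl--Vidussi]
Let $p\colon X\to N$ be an oriented circle bundle over a closed oriented $3$-manifold. A class $\alpha\in H^2(X;\R)$ is symplectic if and only if $\alpha^2>0$ and $p_*\alpha\in H^1(N;\R)$ is fibered.
\end{thr}

Here a class is \emph{symplectic} if it contains a symplectic form compatible with the orientation, and \emph{fibered} if it contains a nonsingular closed $1$-form. Bowden \cite{Bo} extended the theorem to circle actions without fixed points, which covers mapping tori with monodromy of finite order.

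Li and Ni \cite[Question 1.4]{LN} asked which symplectic $4$-manifolds fiber over the circle when the monodromy is arbitrary. They observed that the fiber need not be a fibered $3$-manifold, and they treated Kodaira dimension at most zero. Their paper and \cite{BF} give sufficient conditions for a finite cover to be symplectic. Ni \cite{N1} excluded fibers that are not prime. Our first aim is to answer the question in full.

Let $X$ be a closed oriented $4$-manifold fibering over $S^1$, with connected fiber $Y$ and monodromy $f$. We assume $b_1(Y)>0$, as otherwise $b_2(X)=0$. Suppose that $Y$ is prime and $\pi_1Y$ is not virtually solvable. The geometric decomposition of $Y$ then cuts $X$ into pieces $X_v$, one for each $f$-orbit of pieces of $Y$. Each $X_v$ is foliated by circles. For a Seifert piece these are the Seifert fibers. For a hyperbolic piece the return map is isotopic to a periodic one, and they are the orbits of its suspension. A finite cover $W_v$ of $X_v$ is thus an oriented circle bundle $p_v\colon W_v\to N_v$, and integration along the fiber defines
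\[
\phi_v(\alpha)=p_{v*}(\alpha|_{W_v})\in H^1(N_v;\R),\qquad \alpha\in H^2(X;\R).
\]
Whether this class is fibered does not depend on the choice of $W_v$. For a hyperbolic piece $P$ one can take $W_v=S^1\times P$, and $\phi_v(\alpha)$ is the K\"unneth component.

\begin{thr}\label{main}
Let $X$ be a closed oriented $4$-manifold fibering over $S^1$ with connected fiber $Y$, and let $\alpha\in H^2(X;\R)$ have positive square.
\begin{enumerate}
\item If $Y$ is not prime, $\alpha$ is not symplectic.
\item If $Y$ is prime and $\pi_1Y$ is virtually solvable, $\alpha$ is symplectic.
\item In all other cases, $\alpha$ is symplectic if and only if every $\phi_v(\alpha)$ is fibered.
\end{enumerate}
\end{thr}

Parts (1) and (2) collect known results. Part (3) is the new one.

Our second result concerns the conjecture of Li and Liu \cite{LL} that, on a symplectic $4$-manifold, a class of positive square satisfying Taubes' constraints is symplectic. Vidussi \cite{V} gave counterexamples of the form $S^1\times N$. For mapping tori, finite covers account for every such failure.

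\begin{thr}\label{virtual}
Let $X$ be a closed oriented $4$-manifold fibering over $S^1$ with prime fiber; the fiber is automatically prime if $X$ is symplectic. A class $\alpha\in H^2(X;\R)$ of positive square is symplectic if and only if its pull-back to every finite cover with $b^+>1$ satisfies Taubes' constraints.
\end{thr}

Finally, Theorem \ref{main} produces examples outside the two familiar families of symplectic mapping tori.

\begin{thr}\label{examples}
There are a nonfibered $3$-manifold $Y$ with $H_1(Y;\Z)=\Z$ and diffeomorphisms $f_{m,n}$ of $Y$, $(m,n)\in\Z^2$, whose mapping torus is symplectic exactly when $mn\neq0$. These symplectic manifolds have no nontrivial circle action and are not surface bundles over $T^2$.
\end{thr}

To obstruct symplectic forms we combine Taubes' gluing formula on finite covers with the vanishing theorem of \cite{FV3}. This strategy was used by Ni \cite{N2} for knot surgery in torus bundles. To construct them we use forms that are invariant under a different circle action on each piece, extending \cite{FV2}.

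From now on covers are finite and connected, and cohomology has real coefficients unless otherwise stated.

\section{Fibered classes and Alexander polynomials}

Call a $3$-manifold $N$ \emph{admissible} if it is compact, connected, orientable and irreducible, its boundary is empty or a union of tori, and $\pi_1N$ is not virtually solvable. The group $\pi_1N$ is then \emph{large}: a subgroup of finite index maps onto the free group $F_2$ (see \cite{AFW}).

A closed $1$-form on $N$ is \emph{nonsingular} if neither it nor its restriction to $\partial N$ has a zero. By \cite{Th}, the Thurston norm $\|\cdot\|_T$ is the maximum of finitely many integral linear functions, and the fibered classes fill the open cones over some top dimensional faces of its unit ball. The nonfibered classes therefore form a finite union of closed rational polyhedral cones. A class is fibered if and only if its pull-back to a given cover is. For rational classes this follows from Stallings' theorem, and the general case follows because rational points are dense in such a union.

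Let $A$ be a lattice, $P=\sum n_a a\in\Z[A]$ and $\phi\in\mathrm{Hom}(A,\R)$. We write $P^\phi=\sum n_at^{\phi(a)}$. Such an expression is \emph{monic} if it is nonzero and its highest and lowest coefficients are $\pm1$. Its \emph{degree} is the difference between the highest and lowest exponents. Factors of a monic element are monic. We denote by $\Delta_N$ the multivariable Alexander polynomial, and by $\doteq$ equality up to a sign and a monomial.

Let $\pi_1N\to A$ be an epimorphism onto a nonzero lattice, and let $V$ be a rational representation of $\pi_1N$ with finite image. The twisted Reidemeister torsion $\tau_A(V)\in\Q(A)$ is defined up to $\pm A$, and is zero when the twisted complex is not acyclic. For a primitive class $\psi\colon\pi_1N\to\Z$ we write $\tau_\psi(V)$. We use the following facts; for the first two see \cite{Tu,FV4}.
\begin{itemize}
\item[(T1)] $\tau_A$ is multiplicative under direct sums. If $V$ is the permutation representation of a cover $N'$ with $b_1(N')\ge2$, then $\tau_A(V)$ is the image of $\Delta_{N'}$.
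\item[(T2)] If $A$ has rank at least two, then $\tau_A(V)\in\Z[A]$, and $\tau_A(V)^\psi\doteq\tau_\psi(V)$ for primitive $\psi\colon A\to\Z$.
\item[(T3)] If $\tau_\psi(V)\ne0$, then $\deg\tau_\psi(V)\le\dim V\cdot\|\psi\|_T$ \cite{FK}. If $\|\psi\|_T>0$, equality holds for some $V\neq 0$ \cite{FN}.
\item[(T4)] If $\psi$ is not fibered, then $\tau_\psi(V)=0$ for some $V$ \cite[Theorem 1.1]{FV3}.
\end{itemize}

We need a fibering criterion for real classes. Sikorav \cite{Si} proved one for most closed $3$-manifolds, using Novikov homology. The argument below is different and applies to all admissible manifolds.

\begin{pr}\label{monic}
Let $N$ be admissible and $\phi\in H^1(N)$. Suppose that every cover of $N$ has a further cover $N'$ with $b_1(N')\geq2$ and $\Delta_{N'}^\phi$ monic. Then $\phi$ is fibered.
\end{pr}

\begin{proof}
Every $V$ is a summand of a multiple of the permutation representation of one of the covers $N'$. If $\phi$ is a nonzero multiple of a primitive class $\psi$, then (T1) gives $\tau_\psi(V)\neq0$ for all $V$, and (T4) concludes.

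If $\phi=0$, the coefficients of each $\Delta_{N'}$ add up to $\pm1$, so $\Delta_{N'}^\psi\neq0$ for all $\psi$. By the same argument, every primitive class on every cover of $N$ is fibered. This contradicts largeness, since a class that factors through an epimorphism onto $F_2$ has infinitely generated kernel.

In the remaining case $A=H_1(N;\Z)/\ker\phi$ has rank at least two. Put $\Phi=\mathrm{Hom}(A,\R)\subset H^1(N)$. By (T1) and (T2), every $\tau_A(V)^\phi$ is monic. For $\psi\in\Phi$ let $w_V(\psi)$ be the maximum minus the minimum of $\psi$ on the Newton polytope of $\tau_A(V)$. The function $w_V$ is convex, and $w_V(\phi)=\deg\tau_A(V)^\phi$ because $\phi$ is injective on $A$. Applying (T2) and (T3) to generic rational classes, we get by continuity
\begin{equation}\label{width}
w_V\le\dim V\cdot\|\cdot\|_T\quad\text{on }\Phi .
\end{equation}

We claim that $w_V(\phi)/\dim V$ does not depend on $V$. Let $V$ factor through a finite quotient $Q$, and put $V_H=\Q[Q/H]$ for $H\le Q$. If $H'$ is normal of prime index $p$ in $H$, then
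\[
\tau_A(V_{H'})\doteq\tau_A(V_H)^p\pmod p .
\]
Indeed, the two torsions are those of the cover defined by $H$, twisted by the regular and the trivial representation of $\Z/p$. They are obtained by evaluating an expression $\det B/\prod_i\det(1-g_i)$, where $B$ is a matrix over the group ring and the $g_i$ have nonzero image in $A$ (see \cite{FV4}). Modulo $p$ the regular representation is triangular with trivial diagonal, which gives the congruence.

Monic elements keep their degree modulo $p$, so $w_{V_{H'}}(\phi)=p\,w_{V_H}(\phi)$. Hence all the $V_H$ with $H$ cyclic have the same ratio as the regular representation of $Q$. By Artin's induction theorem, both $V$ and the trivial representation are rational combinations of these $V_H$. As $w_V(\phi)$ and $\dim V$ are additive in $V$, the claim follows.

Suppose that $\phi$ is not fibered. It lies in no rational hyperplane of $\Phi$. It is therefore contained in an open convex cone $U\subset\Phi$ which consists of nonfibered classes and on which $\|\cdot\|_T$ is linear. Fix a primitive $\psi\in U$. By (T2) and (T3), equality holds in (\ref{width}) at $\psi$ for some $V\ne0$; this is trivial if $\|\psi\|_T=0$. A nonpositive convex function on $U$ with a zero vanishes identically, so equality holds at $\phi$. By the claim it holds at $\phi$ for every $V$, and then on all of $U$ for every $V$.

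Thus each $w_V$ is linear near $\psi$. This forces $\psi$ to attain its maximum on the Newton polytope at a single vertex. Hence $\tau_\psi(V)\ne0$ for all $V$, contradicting (T4).
\end{proof}

\section{Block decompositions and basic classes}

We work in a class of manifolds that contains suitable covers of the mapping tori in Theorem \ref{main}(3), as will be shown in Section \ref{tori}.

\begin{df}
A \emph{block decomposition} of a closed connected oriented $4$-manifold $Z$ consists of a finite, possibly empty, family of disjoint $3$-tori $T_e\subset Z$, together with an oriented circle bundle structure $p_v\colon W_v\to N_v$, with $N_v$ admissible, on each component $W_v$ of $Z$ cut along the tori. A \emph{symmetry} is an orientation preserving diffeomorphism of $Z$ that permutes the blocks $W_v$ and sends fibers to fibers.
\end{df}

Every cover of $Z$ inherits a block decomposition. We call the decomposition \emph{efficient} if, for each $v$ and each cover $N'\to N_v$, there is a cover of $Z$ in which the base of every block over $W_v$ covers $N_v$ through $N'$. As before, $\phi_v(\alpha)=p_{v*}(\alpha|_{W_v})$.

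When $b^+(Z)>1$, let
\[
SW_Z=\sum_{\mathfrak s}SW(\mathfrak s)\,[c_1(\mathfrak s)]\in\Z[H^2(Z;\Z)/\mathrm{Tor}].
\]
A class $\alpha$ \emph{satisfies Taubes' constraints} if, among the spin$^c$ structures with nonzero invariant, exactly one maximizes $c_1(\mathfrak s)\cdot\alpha$, and its invariant is $\pm1$. By conjugation symmetry, $SW_Z^\alpha$ is then monic. By \cite{Ta1,Ta2}, the class of a symplectic form satisfies the constraints, and $\deg SW_Z^\alpha=2K\cdot\alpha$, where $K$ is the canonical class.

\begin{thr}\label{blocks}
Let $Z$ have an efficient block decomposition, let $G$ be a finite group of symmetries acting freely, and let $\alpha\in H^2(Z)$ be $G$-invariant with $\alpha^2>0$. The following are equivalent:
\begin{itemize}
\item[(a)] $\alpha$ contains a $G$-invariant symplectic form;
\item[(b)] $\alpha$ satisfies Taubes' constraints on every cover with $b^+>1$;
\item[(c)] every $\phi_v(\alpha)$ is fibered.
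\end{itemize}
Moreover, the canonical class of any symplectic form in the class $\alpha$ satisfies
\begin{equation}\label{canonical}
K\cdot\alpha=\sum_v\|\phi_v(\alpha)\|_T .
\end{equation}
\end{thr}

That (a) implies (b) is Taubes' theorem. In this section we prove that (b) implies (c), together with (\ref{canonical}). The remaining implication is proved in Section \ref{construction}.

The gluing formula requires a class that is nonzero on every $T_e$, and we first arrange for one. Call a block decomposition \emph{rich} if
\begin{itemize}
\item[(R1)] each $\ker\big(H^1(N_v)\to H^1(\partial N_v)\big)$ has dimension at least $3$;
\item[(R2)] each restriction map $H^2(Z)\to H^2(T_e)$ is nonzero.
\end{itemize}
Both properties pass to covers, because pull-back is injective on real cohomology.

\begin{lm}\label{rich}
A manifold with an efficient block decomposition has a rich cover.
\end{lm}

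\begin{proof}
By efficiency, to obtain (R1) it suffices to find a suitable cover of each $N_v$. Start from a cover whose group maps onto $F_2$. The boundary subgroups have cyclic images; let $x_1,\dots,x_m$ generate the nontrivial ones. Choose a finite quotient $Q$ of $F_2$, with $|Q|\ge4$, in which each $x_i$ has order at least $2m$. The kernel $R$ is free of rank $|Q|+1$. In the induced cover at most $|Q|/2$ boundary tori have nontrivial image in $R$, and these images are cyclic. So a subspace of $H^1(R)$ of dimension at least $|Q|/2+1\geq3$ vanishes on the boundary. We may now assume that $Z$ satisfies (R1).

Call $T_e$ \emph{aligned} if the fibers from its two sides are equal up to sign in $H_1(T_e;\Z)$. Pass to a cover of degree at most two, pulled back from the dual graph of the decomposition, and reorient the fibers of some blocks. In this way we can assume that all these signs are positive.

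For each $v$ choose a map $N_v\to S^1$ that is onto on $\pi_1$ and equal to $1$ near $\partial N_v$. These maps assemble to a map $Z\to S^1$. Let $Z'$ be the induced cyclic cover of degree $n$, with $n$ greater than the number $\nu$ of blocks. It still has $\nu$ blocks, while the preimage $S$ of a given $T_e$ consists of $n$ tori, permuted transitively by the deck group. To prove (R2) for $Z'$ it suffices to show that $H^2(Z')\to H^2(S)$ is nonzero.

Suppose that it is zero, and let $Z''$ be $Z'$ cut along $S$. By duality the Mayer--Vietoris map $H^1(S)\to H^2(Z')$ is zero. Hence the difference of the two restrictions $H^1(Z'')\to H^1(S)$ is onto, and $H^1(Z'')\to H^1(\partial Z'')$ has rank at least $3n$.

Let $E\subset H^1(Z'')$ consist of the classes that vanish on the fiber of every block. It has codimension at most $\nu$. On each block, classes $a,b\in E$ are pulled back from classes $a_v,b_v$ on the base. By Stokes' theorem, the integrals of $a_v\cup b_v$ over the boundary tori of all the bases add up to zero. Consider the two terms that come from a $3$-torus not in $S$. If the torus is aligned, they cancel. If it is not, they both vanish, because on it $a$ and $b$ kill two independent homology classes and so are proportional.

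Only the terms from the $2n$ two-tori under $\partial Z''$ remain. The image of $E$ in $H^1(\partial Z'')$ is therefore an isotropic subspace of a symplectic space of dimension $4n$. We get $3n\le 2n+\nu$, a contradiction.
\end{proof}

We recall the gluing theorem of \cite{Ta3}, in the form given in \cite[Section 3]{N2}. Let $Z$ be cut along disjoint $3$-tori, separating or not, and let $\varpi\in H^2(Z)$ be nonzero on each of them. Then $SW_Z$ is, up to sign, the product of the relative invariants of the pieces, pushed forward to $Z$. For $T^2\times D^2$ the relative invariant is the series $\pm x/(1-x^2)$, with $x$ dual to the core. For $S^1\times M$ with $b_1(M)>1$ it is, up to units, $\Delta_M$ with each variable $\gamma\in H_1(M;\Z)$ replaced by the square of the class dual to $S^1\times\gamma$ \cite{MT}.

\begin{pr}\label{product}
If $Z$ is rich, then $b^+(Z)>1$ and, for every $\alpha\in H^2(Z)$,
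\[
SW_Z^\alpha(t)\doteq\prod_v\Delta_{N_v}^{\phi_v(\alpha)}(t^2).
\]
\end{pr}

\begin{proof}
For a loop $\gamma\subset N_v$ let $j_v(\gamma)\in H^2(Z;\Z)$ be dual to the torus $p_v^{-1}(\gamma)$, so that $j_v(\gamma)\cdot\alpha=\phi_v(\alpha)(\gamma)$. Such tori can be made disjoint, so the image of $j_v$ is isotropic. By the Gysin sequence, a class in $H^1(N_v,\partial N_v)$ whose product with the Euler class vanishes comes from $H^2(W_v,\partial W_v)$, and hence from $H^2(Z)$. By (R1), $\phi_v$ has rank at least two. So does $j_v$, and therefore $b^+(Z)\ge2$.

Choose $\varpi$ with $\varpi|_{T_e}\neq0$ for all $e$ and $\phi_v(\varpi)\ne0$ for all $v$. The Euler class of $p_v$ vanishes on $\partial N_v$, so it is dual to a link $L_v$ in the interior of $N_v$. We can take $L_v$ to have two components, with $\phi_v(\varpi)$ nonzero on each. Over the exterior $M_v$ of $L_v$ the bundle is trivial. Thus $Z$ is cut, along $3$-tori on which $\varpi$ is nonzero, into the manifolds $S^1\times M_v$ and one copy of $T^2\times D^2$ for each component $\gamma$ of each $L_v$.

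The map $H_1(M_v;\Z)\to H^2(Z;\Z)$ in the gluing formula factors through $j_v$. By the Torres formula (\cite{Tu}, \cite[Section 3]{N2}), inclusion sends $\Delta_{M_v}$ to $\Delta_{N_v}\prod_{\gamma\subset L_v}(1-\gamma)$, up to units. The resulting factors $1-j_v(\gamma)^2$ cancel the contributions of the copies of $T^2\times D^2$. Hence $SW_Z$ is, up to units, the product of the images of the $\Delta_{N_v}$ under $\gamma\mapsto j_v(\gamma)^2$. Now specialize at $\alpha$.
\end{proof}

\begin{proof}[Proof that (b) implies (c), and of (\ref{canonical})]
Fix $v$ and a cover of $N_v$. By efficiency and Lemma \ref{rich}, it is covered by the base $N'$ of a block in a rich cover of $Z$. The class that $\alpha$ induces on $N'$ is $\pm k$ times the pull-back of $\phi_v(\alpha)$, where $k$ is the covering degree on the fibers. By (b) and Proposition \ref{product}, $\Delta_{N'}^{\phi_v(\alpha)}$ is monic. Proposition \ref{monic} shows that $\phi_v(\alpha)$ is fibered.

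Both sides of (\ref{canonical}) are multiplicative under covers, so we can assume that $Z$ is rich. On an open fibered cone the Alexander norm equals the Thurston norm \cite{Mc}, and in particular it is linear. Hence $\deg\Delta_{N_v}^{\phi_v(\alpha)}=\|\phi_v(\alpha)\|_T$, and (\ref{canonical}) follows by taking degrees in Proposition \ref{product}.
\end{proof}

\section{Nonsingular $1$-forms}

The construction of symplectic forms rests on two lemmas about $3$-manifolds. The first is a relative version of a lemma of \cite{FV2}. We prove it by Sullivan's duality method \cite{Su}.

\begin{lm}\label{positive}
Let $\theta$ be a nonsingular closed $1$-form on a compact connected oriented $3$-manifold $N$. Let $\mu$ be a $3$-form that is positive along $\partial N$ and has $\int_N\mu>0$. If the periods of $\theta$ form a discrete group $c\Z$, write $\theta=q^*ds$ with $q\colon N\to\R/c\Z$, and assume that
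\begin{equation}\label{balanced}
\int_N(h'\circ q)\,\mu=0\qquad\text{for all }h\in C^\infty(\R/c\Z).
\end{equation}
Then $\mu+\theta\wedge d\lambda>0$ for some $1$-form $\lambda$ compactly supported in the interior.
\end{lm}

\begin{proof}
Otherwise the Hahn--Banach theorem gives a nonzero positive functional $m$ on continuous $3$-forms with $m(\mu)\le0$ and $m(\theta\wedge d\lambda)=0$ for all $\lambda$. Write $m=m_\partial+m_0$, where the two measures are carried by the boundary and by the interior. We have $m_\partial(\mu)>0$ unless $m_\partial=0$.

On the interior, $m_0$ is a nonnegative generalized function $u$ with $du\wedge\theta=0$. Take a vector field, tangent to $\partial N$, on which $\theta$ equals $1$. Its flow identifies the universal cover with $L\times\R$, where $L$ is connected and $\theta=ds$. So the lift of $u$ depends only on $s$, and is invariant under the periods. If these are dense, $u$ is constant. If they are discrete, $u$ is the pull-back of a measure on $\R/c\Z$, and $q_*\mu$ is a constant multiple of $ds$ by (\ref{balanced}). In both cases $m_0(\mu)$ is the mean of $u$ times $\int_N\mu$, which is positive unless $m_0=0$. Thus $m(\mu)>0$, a contradiction.
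\end{proof}

The second lemma is known for orientation preserving actions and trivial $\epsilon$; see \cite{EL} for rational classes and \cite{Bo} for real ones. We have to allow signs because a symmetry may reverse the fibers. The proof is an equivariant form of Thurston's count of tangencies \cite{Th}, with minimal surfaces used as in \cite{Ha}.

\begin{lm}\label{equivariant}
Let a finite group $H$ act smoothly on an admissible manifold $N$, and let $\epsilon\colon H\to\{\pm1\}$ be a homomorphism. Let $\phi$ be a fibered class with $h^*\phi=\epsilon(h)\phi$ for all $h$. Then $\phi$ contains a nonsingular closed form $\theta$ with $h^*\theta=\epsilon(h)\theta$. Given an invariant collar, we can take $\theta$ to be pulled back from $\partial N$ near $\partial N$.
\end{lm}

\begin{proof}
Call a form or class \emph{equivariant} if it transforms by $\epsilon$. Assume first that $N$ is closed, and let $C$ be the open fibered cone containing $\phi$. Equivariant classes form a rational subspace, so $\phi=\sum_{i=0}^kc_i\psi_i$ with $c_i>0$ and $\psi_i\in C$ primitive and equivariant.

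Let $\psi$ be one of the $\psi_i$, and fix any invariant metric. The fiber dual to $\psi$ is homotopic to a least area surface $S$ \cite{SY}. By \cite[Theorems 5.1 and 6.2]{FHS}, $S$ is embedded, since it is not null-homologous, and any two of its translates are equal or disjoint. The translates are parallel fibers; coorient each so that it is dual to $\psi$. Let $y$ be the signed distance to their union. For an even bump function $\chi\ge0$ with small support, $\beta=\chi(y)\,dy$ is a closed equivariant form whose class is a positive multiple of $\psi$.

We start with $\psi=\psi_0$. The translates of $S$ cut $N$ into copies of $S\times[0,1]$. By \cite[Theorem 8.1]{MS}, the stabilizer of each copy preserves a product structure. We can thus choose interval coordinates $s$, increasing along the coorientations, so that $h$ carries $s$ to $s$ if $\epsilon(h)=1$ and to $1-s$ otherwise. Take the support of $\chi$ so small that $ds(\nabla y)>0$ on the support of $\beta$. Take $\rho\ge0$ with $\rho(s)=\rho(1-s)$, vanishing near $0$ and $1$, and positive wherever $\beta$ vanishes. Then $\beta+\rho(s)\,ds$ is nonsingular and equivariant, and a positive multiple of it represents $c_0\psi_0$.

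Now let $\theta$ be nonsingular and equivariant with $[\theta]\in C$. We show that $[\theta]+c\psi$ has such a representative for every $c>0$, which proves the closed case by induction. Apply Lemma \ref{positive} to $\mu=\theta\wedge\sigma_0$, with $\sigma_0$ closed and $\int\mu>0$. We get a closed $2$-form $\sigma$ with $\theta\wedge\sigma>0$. After averaging with the signs $\epsilon(h)\deg h$, it is invariant up to sign. Choose an invariant metric in which $\ker\sigma\perp\ker\theta$ and $\sigma$ is the area form of $\ker\theta$. The leaves of $\theta$ are calibrated by $\sigma$, hence minimal.

Construct $S$ in this metric. As $[\theta]$ and $\psi$ lie in the same fibered cone, the Euler class of $\ker\theta$ satisfies $e(\ker\theta)\cdot[S]=\chi(S)<0$ \cite{Th}. If $S$ is a leaf, this shows that its two coorientations agree. Otherwise, by the local theory of minimal surfaces, $S$ has finitely many tangencies with the leaves, each of negative index. Let $I_+$ and $I_-$ be the sums of the indices at the tangencies where the coorientations agree and disagree. Then
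\[
I_++I_-=\chi(S)=e(\ker\theta)\cdot[S]=I_+-I_-,
\]
so there are no tangencies of the second kind. In either case $\theta$ is nowhere a negative multiple of $dy$ near $S$, and by equivariance the same holds near its translates. If the support of $\beta$ is small, $\theta+t\beta$ is therefore nonsingular for all $t\geq0$, as required.

If $\partial N\neq\emptyset$, apply the closed case to the double of $N$, the doubled class, and the group $H\times\Z/2$, with $\epsilon=1$ on the reflection. The resulting form has no normal component along $\partial N$, so its restriction $\theta_\partial$ to $\partial N$ has no zeros. On the collar, with coordinate $r$, write $\theta=\theta_\partial+du$, where $u$ vanishes on $\partial N$. Multiply $u$ by a cutoff function of $r$ that vanishes near $0$ and equals $1$ for $r\ge\delta$. For small $\delta$ the new form is still nonzero on each torus $r=\mathrm{const}\le\delta$.
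\end{proof}

\section{Representing a class by a symplectic form}\label{construction}

We now prove that (c) implies (a) in Theorem \ref{blocks}. Efficiency plays no role here. We identify forms on $N_v$ with their pull-backs to $W_v$.

\medskip\noindent{\bf Step 1: a linear model near the tori.}
Use a $G$-invariant metric to parametrize the fibers at constant speed with period one. This gives free circle actions on the blocks, whose generators $\xi_v$ are permuted by $G$ up to sign. The classes $\phi_v(\alpha)$ are permuted with the same signs. Applying Lemma \ref{equivariant} to one block in each orbit, we obtain nonsingular representatives $\theta_v$ such that $G$ permutes the pairs $(\xi_v,\theta_v)$ up to a common sign.

Fix invariant tubular neighborhoods $(-3,3)\times T_e$ on which $G$ acts by $(r,x)\mapsto(\pm r,gx)$. By \cite[Theorem 2.1]{MS} there is a $G$-invariant flat metric $g_0$ on $\bigcup T_e$. We are free to move the bundle structures, with $\xi_v$ and $\theta_v$, by a $G$-equivariant isotopy of $\coprod W_v$. We claim that in this way $\xi_v$ and $\theta_v$ can be made to agree, on each side of each torus, with a $g_0$-parallel vector field and a $g_0$-parallel form on $T_e$.

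By the uniqueness of invariant collars and the last part of Lemma \ref{equivariant}, we can assume that near $r=0$ they come from $T_e$ and do not depend on $r$. Fix a side of $T_e$, and let $H$ be its stabilizer. The circle bundle $T_e\to T^2$ has a closed connection form $\eta$, and $T^2$ has a closed form $\theta'$ with $\theta_v\wedge\theta'>0$. After averaging, both are $H$-invariant up to sign. Then $g_1=\eta^2+\theta_v^2+\theta'^2$ is an $H$-invariant flat metric for which $\xi_v$ and $\theta_v$ are parallel.

By Bieberbach's theorem, the identity of $T_e/H$ is homotopic to an affine diffeomorphism from $g_0$ to $g_1$. It is isotopic to it by \cite{Wa}, since closed orientable flat $3$-manifolds are Haken. Lift this isotopy to $T_e$, extend it over the collar, and transport it by $G$. After shrinking the neighborhoods and rescaling $r$, this proves the claim.

Let $\sigma_e$ be the parallel $2$-form representing $\alpha|_{T_e}$. On each side of $T_e$ we have
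\begin{equation}\label{contraction}
\iota_{\xi_v}\sigma_e=\theta_v\ne0,
\end{equation}
as the two forms are parallel and cohomologous. Choose connection forms $\eta_v$ on the blocks which, for $|r|\le2$, are pulled back from parallel forms on the tori.

\medskip\noindent{\bf Step 2: adapted forms.}
Let $W_v^0$ be $W_v$ with the region $|r|<1$ removed, and let $N_v^0$ be its base. Call a closed form $\omega$ in the class $\alpha$ \emph{adapted} if
\begin{itemize}
\item[(i)] $\iota_{\xi_v}\omega=\theta_v$ on each $W_v^0$;
\item[(ii)] $\omega=\sigma_e+dr\wedge\ell_e(r)$ on each $[-1,1]\times T_e$, where $\ell_e(r)$ is a path of parallel $1$-forms.
\end{itemize}
The adapted forms make up a $G$-invariant affine space. The difference of two of them has square zero at every point, because it is either annihilated by $\xi_v$ or divisible by $dr$. So the map $\omega\mapsto\omega\wedge\omega$ is affine on this space, and the adapted symplectic forms make up a convex set. It is therefore enough to find one of them and average it over $G$.

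We first find an adapted form. Take a representative of $\alpha$ equal to $\sigma_e$ for $|r|\le2$, and average it over the circle action on each block. The result $\omega_v$ satisfies $\iota_{\xi_v}\omega_v=\theta_v+du_v$ for a function $u_v$ on $N_v$. By (\ref{contraction}), $u_v$ is locally constant for $|r|\le2$. The forms $\omega_v+d(u_v\eta_v)$ satisfy (i) and equal $\sigma_e$ for $|r|\le2$, so they glue to a closed form on $Z$. Its class agrees with $\alpha$ on each block.

Fix a function $\rho$ of integral one supported in $(-1,1)$. By Mayer--Vietoris, adding suitable forms $\rho(r)\,dr\wedge\ell_e$, with $\ell_e$ parallel, yields an adapted form $\omega$.

\medskip\noindent{\bf Step 3: distributing the volume.}
Let $\mathrm{vol}_e$ be the parallel volume form of total mass one on $T_e$, with $dr\wedge\mathrm{vol}_e$ positive. On $[-2,2]\times T_e$ we have $\omega^2=a_e(r)\,dr\wedge\mathrm{vol}_e$. If a parallel form $k$ kills $\xi_v$ and is independent of $\theta_v$, then $k\wedge\sigma_e\neq0$ by (\ref{contraction}). Interpolating between such forms for the two sides, we get a path $k_e(r)$ of parallel forms with
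\[
2k_e(r)\wedge\sigma_e=\mathrm{vol}_e,\qquad k_e(r)(\xi_v)=0\ \text{ for }|r|\ge1,
\]
where $\xi_v$ is the generator on the corresponding side.

Let $b$ be any function supported in $(-2,2)$ with integral zero. Put $\bar k=\int b\,k_e\,dr$, so that $\bar k\wedge\sigma_e=0$. The form $dr\wedge(b\,k_e-\rho\,\bar k)$ is exact on $Z$. Adding it to $\omega$ keeps $\omega$ adapted, and replaces $a_e$ by $a_e+b$.

We can use this to make each $a_e$ a small positive constant on $[-1,1]$, and also to move any amount of volume between the two manifolds $W_v^0$ adjacent to $T_e$. Since $Z$ is connected and $\alpha^2>0$, we can arrange that $\omega^2>0$ for $|r|\le1$ and that $\int_{W_v^0}\omega^2>0$ for all $v$.

\medskip\noindent{\bf Step 4: positivity on the blocks.}
We drop the index $v$. On $W^0$ the form $\mu=\theta\wedge\omega$ is closed and annihilated by $\xi$, so it descends to $N^0$. Moreover $\omega^2=2\eta\wedge\mu$. For the induced orientation of $N^0$, Step 3 says that $\mu$ is positive along the boundary and has positive integral.

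If the periods of $\theta$ are discrete, we must check (\ref{balanced}). We can assume that $h$ has mean zero, so that $(h\circ q)\,\theta$ is exact. Using $d\eta\wedge\omega=\eta\wedge d\eta\wedge\theta$ and Stokes' theorem, we find
\begin{align*}
\int_{N^0}(h'\circ q)\,\mu&=\int_{W^0}\eta\wedge d(h\circ q)\wedge\omega\\
&=\int_{N^0}(h\circ q)\,\theta\wedge d\eta-\int_{\partial W^0}(h\circ q)\,\eta\wedge\omega .
\end{align*}
The first term vanishes because the curvature $d\eta$ is closed and is zero near the boundary. On each boundary component, $\eta\wedge\omega=\eta\wedge\sigma_e$ is the product of $\theta$ with a parallel $2$-form. So the second integrand is exact, and that term vanishes too.

Lemma \ref{positive} now gives $\lambda$, supported in the interior of $N^0$, such that
\[
(\omega+d\lambda)^2=2\eta\wedge(\mu+\theta\wedge d\lambda)>0\quad\text{on }W^0 .
\]
Doing this on every block produces an adapted symplectic form. The proof of Theorem \ref{blocks} is complete. \qed

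\section{Symplectic mapping tori}\label{tori}

We return to the mapping torus $X$ of $f\colon Y\to Y$. The standard facts on $3$-manifolds used below can be found in \cite{AFW}. We also need the following result of Wilton and Zalesskii \cite{WZ}, as stated in \cite[Lemma 4.1]{FV3}.
\begin{itemize}
\item[(E)] Let $Y$ be irreducible. Given a finite index subgroup in the group of each JSJ piece, there is a finite index normal subgroup of $\pi_1Y$ that meets the group of each piece inside the given subgroup.
\end{itemize}
Passing to a smaller subgroup, we can take it to be characteristic.

\begin{pr}\label{cover}
Let $Y$ be closed and admissible, with $b_1(Y)>0$. Then $X$ has a regular cover $Z$ with an efficient block decomposition, on which the deck group acts by symmetries. The blocks are the components of the preimages of the pieces $X_v$, with the circles described in the introduction as fibers.
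\end{pr}

\begin{proof}
The geometric decomposition cuts $Y$ along a family $\mathcal S$ of tori and Klein bottles, unique up to isotopy. The pieces are Haken, and each is hyperbolic or Seifert fibered over a hyperbolic orbifold. Isotope $f$ so that it preserves $\mathcal S$. Cutting $X$ along the mapping torus of $f|_{\mathcal S}$ gives the $X_v$, each the mapping torus of the first return map on a piece $P_v$.

If $P_v$ is hyperbolic, the return map is isotopic to a periodic map, by Mostow rigidity and \cite{Wa}. If $P_v$ is Seifert, it is isotopic to a fiber preserving map. The isotopies need not fix the boundary: we use them only to identify each $X_v$ with the mapping torus of the new map, and so to foliate it by circles.

A power of $f$ is isotopic to the identity on each component of $\mathcal S$ (compare \cite[Section 2]{LN}). Indeed, the Klein bottle has finite mapping class group, while a torus either is adjacent to a hyperbolic piece or carries two distinct Seifert slopes. By (E), $Y$ has a characteristic cover $Y'$ in which $\mathcal S$ lifts to tori and the Seifert fibrations lift to orientable circle bundles.

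Lift $f$ to $Y'$ and take the mapping torus of a sufficiently divisible power. In this cover of $X$ the cutting hypersurfaces are $3$-tori and the foliations are orientable circle bundles. Each base is either a cover of a hyperbolic piece or a surface bundle over $S^1$ whose fiber has negative Euler characteristic, so it is admissible. Let $Z$ be a further cover that is regular over $X$. Its deck group acts by symmetries, because the foliations are lifted from $X$.

To prove efficiency, write $\pi_1X_v=\pi_1P_v\rtimes\langle t\rangle\le\pi_1X$, and let $\Lambda\le\pi_1X_v$ have finite index. By (E) there is a characteristic subgroup $\Gamma\le\pi_1Y$ of finite index with $\Gamma\cap\pi_1P_v\subset\Lambda$. Choose $m>0$ with $t^m\in\Lambda$. Then $\Gamma\langle t^m\rangle$ has finite index in $\pi_1X$, and it meets $\pi_1X_v$ in $(\Gamma\cap\pi_1P_v)\langle t^m\rangle\subset\Lambda$. Intersecting its normal core with $\pi_1Z$ gives the required cover.
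\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{virtual}]
As $\alpha^2>0$ and $\chi(X)=0$, we have $b_1(X)\ge2$. So $f$ fixes a nonzero class in $H^1(Y)$. Ni \cite{N1} proved that $X$ is not symplectic if $Y$ is reducible and different from $S^1\times S^2$ and $\R P^3\#\R P^3$. The latter has $b_1=0$, so this gives (1).

In case (2), $Y$ is $S^1\times S^2$ or is covered by a torus bundle. In the first case $f$ is isotopic to the identity or to the Gluck twist \cite{Gl}. Then $X$ is an $S^2$-bundle over $T^2$, which is minimal with $b^+=1$, and every class of positive square is symplectic \cite{LL}. In the second case $X$ is an orientable $T^2$-bundle over $T^2$ \cite[Section 3]{LN}, and the same conclusion holds by \cite{Ge}. This proves (2). With Taubes' theorem, it also proves Theorem \ref{virtual} for these fibers.

In the remaining case $Y$ is admissible. Apply Theorem \ref{blocks} to the cover $Z$ of Proposition \ref{cover}, its deck group, and the pull-back of $\alpha$. Condition (a) says that $\alpha$ is symplectic on $X$, and (c) is the condition in Theorem \ref{main}(3). Finally, Taubes' constraints on the covers of $X$ imply (b), and they hold whenever $\alpha$ is symplectic.
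\end{proof}

\begin{co}
In case (3) of Theorem \ref{main}, $X$ is symplectic if and only if some class $\alpha$, of arbitrary square, has all $\phi_v(\alpha)$ fibered. In that case $X$ is symplectic with both orientations, and every hyperbolic piece of $Y$ fibers over $S^1$.
\end{co}

\begin{proof}
Given such an $\alpha$, work on $Z$ and choose a loop $\gamma\subset N_v$ with $\phi_v(\alpha)(\gamma)\ne0$. Let $\beta$ be the sum of the deck translates of $j_v(\gamma)$. It descends to $X$. Tori of fibers can be made disjoint, so $\beta^2=0$ and $\phi_w(\beta)=0$ for all $w$, while $\alpha\cdot\beta\neq0$. Hence $(\alpha+t\beta)^2$ takes both signs, and Theorem \ref{main} gives all the assertions.
\end{proof}

\noindent{\bf Remarks:} 1. Theorem \ref{blocks} also applies to any closed oriented manifold obtained by gluing products $S^1\times N_v$, with $N_v$ cusped hyperbolic, by arbitrary diffeomorphisms of their boundary $3$-tori. Indeed, given finite index subgroups of the $\pi_1N_v$, there are an integer $k$ and smaller normal subgroups $\Lambda_v$ of finite index that meet every cusp group in $k\Z^2$; see the proof of \cite[Lemma 4.1]{FV3}. The groups $k\Z\times\Lambda_v$ meet every boundary group in the characteristic subgroup $k\Z^3$. Copies of the corresponding covers can therefore be glued, and the decomposition is efficient.

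2. Our obstruction depends on finite covers. It does not address the question, raised in \cite{V}, of whether the conjecture of Li and Liu fails on a simply connected manifold.

\section{Construction of the examples}

Let $M$ be a hyperbolic $3$-manifold with two boundary tori $T_\pm$. Identify them to a single torus $T$ so as to get a closed oriented manifold $Y$. For $c\in H_1(T;\Z)$, let $f_c$ be the Dehn twist $(x,r)\mapsto(x+rc,r)$, supported on a collar $T\times[0,1]$, and let $X_c$ be its mapping torus. For $\phi\in H^1(M)$, denote by $\phi_\pm\in H^1(T)$ the two restrictions.

\begin{pr}\label{twist}
For $c\ne0$, the manifold $X_c$ is symplectic if and only if $M$ has a fibered class $\phi$ with $\phi_+(c)=\phi_-(c)$.
\end{pr}

\begin{proof}
There is a single piece $S^1\times M$. Up to the sign of $c$, its boundary components are glued by the shear $(s,x)\mapsto(s,x+sc)$. Consider a class $[ds]\cup\phi+\beta$ on $S^1\times M$, with $\beta\in H^2(M)$. The number $\kappa=\beta(T_+)=\beta(T_-)$ can take any real value. If $\Omega$ is the unit area form of $T$, the shear pulls $\Omega$ back to $\Omega+ds\wedge\iota_c\Omega$. So the class extends to $X_c$ if and only if
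\[
\phi_--\phi_+=\kappa\,\iota_c\Omega .
\]
For a given $\phi$, this can be solved for $\kappa$ exactly when $\phi_+(c)=\phi_-(c)$. Now apply the Corollary.
\end{proof}

In particular, if $M$ is fibered, then for every gluing of $T_+$ to $T_-$ the manifold $Y$ is the fiber of a symplectic mapping torus. It suffices to take $\phi$ integral and $c\neq0$ in the kernel of $\phi_--\phi_+$.

\begin{proof}[Proof of Theorem \ref{examples}]
Let $M$ be the exterior of the Whitehead link, with meridians $\mu_i$ and longitudes $\lambda_i$. The longitudes are null-homologous in $M$. A class with $\phi(\mu_1)=a$ and $\phi(\mu_2)=b$ is fibered exactly when $ab\ne0$ (see \cite{Th}).

Glue $\mu_1$ to $\lambda_2$ and $\lambda_1$ to $\mu_2$. Then $H_1(Y;\Z)=\Z$, and the generator of $H^1(Y;\Z)$ is dual to $T$. It has Thurston norm zero and $Y$ is not a torus bundle, so $Y$ is not fibered. In particular $X_0=S^1\times Y$ is not symplectic.

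Let $f_{m,n}=f_c$ with $c=m\mu_1+n\lambda_1$. For $c\neq0$, Proposition \ref{twist} asks for a solution of $ma=nb$ with $ab\neq0$. One exists exactly when $mn\neq0$.

We have $H_1(X_c;\Z)=\Z^2$, and the commutator subgroup of $\pi_1X_c$ is the kernel of $\pi_1Y\to\Z$. By Stallings' theorem this kernel is not finitely generated, so $X_c$ is not a surface bundle over $T^2$.

Finally, $\pi_1X_c$ is an HNN extension of $\Z\times\pi_1M$ along proper subgroups. Its center therefore lies in the edge group $\Z^3$ and is central in the vertex groups on both sides. The centers of these are generated by the two circle factors, which are independent in $\Z^3$ when $c\ne0$. So the center of $\pi_1X_c$ is trivial. As $X_c$ is aspherical, it has no nontrivial circle action \cite{CR}.
\end{proof}

\end{document}
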